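\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\net}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\lin}{lin}

\title{Fano receivers and the largest gap between linear and non-linear network coding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how much can be lost by restricting a network with $n$ messages to linear codes. For every $n\ge4$ we construct a network of capacity at least $1$ in which every vector-linear code, over every finite field, has rate at most $18/n$. The loss never exceeds a factor of $n$, so the largest gap is $\Theta(n)$. This answers a question of Blasiak, Kleinberg and Lubetzky, who proved a gap of $n^{\eps}$ for some small $\eps>0$. We also show that nearly the whole gap occurs in index coding. There are instances on $n$ messages whose broadcast rate is $\exp(O((\log\log n)^2))$, although every vector-linear code has rate $(1-o(1))n$. Finally, for index coding on undirected graphs, where the network has only $O(n)$ nodes, we obtain a gap of $n^{1-o(1)}$.
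\end{abstract}

\section{Introduction}

In \emph{Network Coding}~\cite{ACLY}, messages travel from sources to receivers through a network whose internal nodes may compute arbitrary functions of their inputs. Most known codes are \emph{linear}: the messages are vectors over a finite field and each node applies a linear map.\footnote{Throughout the paper, linear means vector-linear. Both the field and the block length may be chosen to suit the network.} When there is a single message such codes achieve capacity, by a theorem of Li, Yeung and Cai~\cite{LYC}. With several messages they need not. Dougherty, Freiling and Zeger~\cite{DFZ} joined a network based on the Fano matroid to one based on the non-Fano matroid, and showed that the capacity of the result is $\frac{11}{10}$ times its linear capacity.

Blasiak, Kleinberg and Lubetzky~\cite{BKL} proved that this ratio, which we call the \emph{gap}, can be polynomial in the number $n$ of messages. They amplified a constant gap to $\Omega(n^\eps)$, for some small $\eps>0$, by means of lexicographic products. They also raised the question of whether the gap can reach $n^{1-\eps}$, or even $\Theta(n)$. Lovett~\cite{Lovett} later obtained unbounded gaps from another composition operation. Pe\~na and Sarria~\cite{PS} extended the method of~\cite{BKL} to other sets of characteristics and corrected one of its rank inequalities. (We do not use those inequalities.)

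The examples in~\cite{BKL} are instances of \emph{index coding}~\cite{BK,BBJK}. Here a single sender knows all $n$ messages, and each receiver wants one message and already knows some others. The broadcast rate $\beta$ is the least number of bits, per message bit, that the sender must broadcast to satisfy everyone. The linear rate $\lambda$ is the same quantity for linear codes. In this setting Lubetzky and Stav~\cite{LS} had constructed graphs with $\beta\le n^{o(1)}$ on which scalar linear codes over one prescribed field have rate $n^{1-o(1)}$. Against all fields at once, their lower bound is of order $\sqrt n$. Their product argument also applies to vector-linear codes (see Bukh and Cox~\cite{BC}), so it yields a gap of $n^{1/2-o(1)}$. We know of no larger gap in the literature, for index coding or for general networks.

\subsection{Contributions}

Our main result settles the question of~\cite{BKL} in its stronger form.

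\begin{theorem}\label{thm:network}
For every $n\ge4$ there is an explicit network with $n$ messages whose capacity is at least $1$ and whose linear capacity is at most $18/n$. Conversely, the capacity of any network with $n$ messages is at most $n$ times its linear capacity.
\end{theorem}

Like~\cite{DFZ,BKL}, we play the Fano and non-Fano configurations against each other. However, we make no use of amplification. We replace each of the three coordinates of the configuration by a block of about $n/3$ messages, and we include a receiver for every choice of blocks. No two of the edges that we compare can then tell which of $n/3$ messages is being demanded. In the wrong characteristic, linear decoding forces such pairs of edges to isolate the demanded message. They must therefore isolate a constant fraction of all the messages.

The network of Theorem~\ref{thm:network} has $2^{\Theta(n)}$ nodes and many coding edges. Our other two results show that a gap of $n^{1-o(1)}$ needs neither feature. The first concerns index coding, where a single edge does all the coding.

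\begin{theorem}\label{thm:index}
There are explicit index coding instances $G$ on $n$ messages with the following parameters.
\begin{enumerate}[(i)]
\item For every $n\ge 4$,
\[
\beta(G)\le\exp\big(O((\log\log n)^2)\big)\quad\text{and}\quad\lambda(G)\ge n-O(n/\log n).
\]
\item For every $0<\eps\le\frac12$ and every power of two $n\ge4$,
\[
\beta(G)\le(\log_2 n)^{O(\log(1/\eps))}\quad\text{and}\quad\lambda(G)\ge\tfrac13n^{1-\eps},
\]
and $G$ has $n^{O(\log(1/\eps))}$ receivers.
\end{enumerate}
\end{theorem}

Thus in part~(i) no linear code is noticeably better than broadcasting every message uncoded. For comparison, the $O(n\log\log n/\log n)$-approximation of $\beta$ in~\cite{BKL2} is attained by linear codes. So a gap of $\Theta(n)$ is impossible in index coding, and part~(i) is optimal up to a factor quasi-polynomial in $\log n$. We do not determine the exact order of the gap in this setting.

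In these instances the messages are indexed by $\F_p^k$, and the side information is given by affine subspaces of codimension $j$. In characteristic $p$ the sender can use a Reed--Muller code. In any other characteristic we show that passing to a hyperplane squares the relative dimension of a linear code, and we iterate this $j$ times.

The last result concerns index coding on undirected graphs. The corresponding network has $2n+2$ nodes and one receiver per message.

\begin{theorem}\label{thm:graph}
For every $n\ge4$ there is an explicit undirected graph $G$ on $n$ vertices with $\beta(G)\le R$ and $\lambda(G)\ge n/R$, where $R=\exp\big(O(\sqrt{\log n\log\log n}\,)\big)$.
\end{theorem}

Most of the ingredients of this theorem are known. The graphs are those of Frankl and Wilson~\cite{FW}, and the rank arguments follow Haemers~\cite{Haemers}, Alon~\cite{Alon} and~\cite{LS}. Bukh and Cox~\cite{BC} used the same graphs to separate characteristic $p$ from all larger characteristics. What we add is an integrality observation that covers the smaller characteristics too, so that two graphs suffice to defeat every field.

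Section~\ref{sec:defs} fixes the models. Section~\ref{sec:graded} proves the squaring inequality, and Section~\ref{sec:index} deduces Theorem~\ref{thm:index} from it. Theorem~\ref{thm:graph} is proved in Section~\ref{sec:graph}. Theorem~\ref{thm:network} is proved in Section~\ref{sec:network}, which can be read directly after Section~\ref{sec:defs}.

\section{Definitions}\label{sec:defs}

A \emph{network} $\net$ is a finite directed acyclic multigraph with unit-capacity edges. Each of its $n$ messages originates at one source node. There is at least one \emph{receiver}, that is, a node demanding a message that originates elsewhere. In a \emph{$(t,\ell)$ code} over a finite alphabet $\Sigma$ with $|\Sigma|\ge2$, each message lies in $\Sigma^t$. Each edge carries an element of $\Sigma^\ell$, computed from the information available at its tail. Every receiver must recover its demand for all values of the messages. The code is \emph{linear} if $\Sigma$ is a field and all edge functions are linear. The \emph{capacity} $\capa(\net)$ is the supremum of $t/\ell$ over all codes. The \emph{linear capacity} $\lin(\net)$ is the supremum over all linear codes over all finite fields.

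For index coding we keep the notation of~\cite{BKL}. An instance is a pair $G=(V,E)$, where $V$ indexes the messages. An element $(v,S)\in E$, with $S\subseteq V\setminus\{v\}$, is a receiver that wants $x_v$ and knows $x_u$ for all $u\in S$. An undirected graph is regarded as the instance in which each vertex wants its own message and knows those of its neighbors. If $\beta_t(G)$ is the least number of broadcast bits that satisfies all receivers when messages have $t$ bits, then $\beta(G)=\lim_{t\to\infty}\beta_t(G)/t$. For a finite field $\F$, let $\lambda^\F(G)$ be the infimum of $\ell/t$ over all valid linear encodings $(\F^t)^V\to\F^\ell$, and let $\lambda(G)=\inf_\F\lambda^\F(G)$. Note that $\beta$ and $\lambda$ measure cost, whereas $\capa$ and $\lin$ measure throughput.

We describe linear codes by spaces of linear forms. When the messages lie in $\F^t$, let $X_v$ be the $t$-dimensional space of linear forms in $x_v$. Put $X=\bigoplus_vX_v$ and $X_S=\bigoplus_{v\in S}X_v$. We write $\pi_S:X\to X_S$ for the coordinate projection, and $\pi_v$ for $\pi_{\{v\}}$.

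\begin{lemma}\label{lem:decode}
A receiver whose observations are linear forms spanning $Y\subseteq X$ can recover $x_v$ if and only if $X_v\subseteq Y$. In particular, if the forms broadcast by a linear index code span $W$, then every receiver $(v,S)$ satisfies
\begin{equation}\label{eq:decode}
\pi_v\big(W\cap X_{S\cup\{v\}}\big)=X_v .
\end{equation}
\end{lemma}

\begin{proof}
The condition is clearly sufficient. If some $f\in X_v$ lies outside $Y$, then there is an input on which all of $Y$ vanishes and $f$ does not. The receiver cannot distinguish this input from zero. In index coding the condition reads $X_v\subseteq W+X_S$. Writing $f\in X_v$ as $w+g$ with $w\in W$ and $g\in X_S$, we get $w\in X_{S\cup\{v\}}$ and $\pi_v(w)=f$.
\end{proof}

We need two operations on instances. For $U\subseteq V$, the \emph{restriction} $G[U]$ has message set $U$ and a receiver $(v,S\cap U)$ for each $(v,S)\in E$ with $v\in U$. The \emph{union} of $G_1=(V_1,E_1)$ and $G_2=(V_2,E_2)$ is $G_1\cup G_2=(V_1\cup V_2,E_1\cup E_2)$, where $V_1$ and $V_2$ may overlap. The use of unions to mix characteristics goes back to~\cite{DFZ,LS}.

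\begin{lemma}\label{lem:operations}
Restrictions and unions have the following properties.
\begin{enumerate}[(i)]
\item $\lambda^\F(G)-|V\setminus U|\le\lambda^\F(G[U])\le\lambda^\F(G)$.
\item Let $p_1\ne p_2$ be primes, and suppose for $a=1,2$ that $\lambda^\F(G_a)\ge L$ whenever $\chr\F\ne p_a$. Then
\[
\lambda(G_1\cup G_2)\ge L\quad\text{and}\quad\beta(G_1\cup G_2)\le\lambda^{\F_{p_1}}(G_1)+\lambda^{\F_{p_2}}(G_2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A code for $G$ gives one for $G[U]$ when the messages outside $U$ are set to zero. A code for $G[U]$ gives one for $G$ when those messages are broadcast uncoded. This proves~(i).

In the same way, a linear code for $G_1\cup G_2$ gives one for each $G_a$. The characteristic of any field differs from $p_1$ or from $p_2$, so $\lambda(G_1\cup G_2)\ge L$. Concatenating two broadcasts shows that $\beta(G_1\cup G_2)\le\beta(G_1)+\beta(G_2)$. Finally, $\beta\le\lambda^\F$ for every $\F$. Indeed, $r$ copies of a linear code carry messages of $\lfloor rt\log_2|\F|\rfloor$ bits using $\lceil r\ell\log_2|\F|\rceil$ bits, and we may let $r\to\infty$.
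\end{proof}

\section{Graded subspaces}\label{sec:graded}

This section contains the linear algebra behind Theorem~\ref{thm:index}. Fix a prime $p$ and let $\Gamma=\F_p^k$. Let $\F$ be a finite field containing an element $\omega$ of multiplicative order $p$; in particular $\chr\F\ne p$.

A \emph{graded space} is a finite-dimensional $\F$-vector space $X=\bigoplus_{u\in\Gamma}X_u$. The summands may have different dimensions, and some may be zero. We define $X_S$ and $\pi_u$ as before. A subspace $Z$ is \emph{graded} if $\pi_u(Z)\subseteq Z$ for all $u$. In that case $X/Z=\bigoplus_uX_u/(Z\cap X_u)$ is again a graded space.

For $h\in\Gamma$, let $T_h$ be the automorphism of $X$ that multiplies each $X_u$ by $\omega^{h\cdot u}$. Then $T_gT_h=T_{g+h}$, and orthogonality of characters gives
\begin{equation}\label{eq:fourier}
\pi_u=p^{-k}\sum_{h\in\Gamma}\omega^{-h\cdot u}\,T_h .
\end{equation}
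Hence a subspace invariant under every $T_h$ is graded.

\begin{definition}
A \emph{pair} $(X,W)$ consists of a nonzero graded space $X$ and an arbitrary subspace $W\subseteq X$. Its \emph{density} is $\delta=\dim W/\dim X$. The pair is \emph{balanced} if $\dim(W\cap Z)\le\delta\dim Z$ for every graded subspace $Z$. It is \emph{$j$-local} if
\[
\pi_u(W\cap X_A)=X_u
\]
for every affine subspace $A\subseteq\Gamma$ of codimension at most $j$ and every $u\in A$.
\end{definition}

The next lemma says that in a balanced pair, the subspaces $T_hW$ overlap no more than independent random sets of density $\delta$ would. Its proof adapts the standard argument for the uniqueness of a maximal destabilizing subobject, as in Harder and Narasimhan~\cite{HN}.

\begin{lemma}[Squaring Inequality]\label{lem:square}
If $(X,W)$ is a balanced pair of density $\delta$ and $h\in\Gamma$ is uniformly random, then
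\[
\E_h\dim(W\cap T_hW)\le\delta^2\dim X .
\]
\end{lemma}

\begin{proof}
For a subspace $U\subseteq X$, put
\[
\varphi(U)=\E_h\dim(U\cap T_hW)-\delta\dim U .
\]
We must show that $\varphi(W)\le0$. For any subspaces $U,U',Y$, the space $(U+U')\cap Y$ contains $(U\cap Y)+(U'\cap Y)$. Therefore
\[
\dim\big((U+U')\cap Y\big)+\dim(U\cap U'\cap Y)\ge\dim(U\cap Y)+\dim(U'\cap Y),
\]
with equality when $Y=X$. It follows that
\begin{equation}\label{eq:super}
\varphi(U+U')+\varphi(U\cap U')\ge\varphi(U)+\varphi(U').
\end{equation}
Moreover $\varphi(T_gU)=\varphi(U)$ for all $g\in\Gamma$, because $T_gU\cap T_hW=T_g(U\cap T_{h-g}W)$.

Among the subspaces maximizing $\varphi$, let $Z$ be one of largest dimension. Applying~\eqref{eq:super} to $Z$ and $T_gZ$ gives
\[
\varphi(Z+T_gZ)\ge2\varphi(Z)-\varphi(Z\cap T_gZ)\ge\varphi(Z).
\]
By the choice of $Z$ we get $T_gZ=Z$ for every $g$. Thus $Z$ is graded by~\eqref{eq:fourier}, and $\dim(Z\cap T_hW)=\dim(Z\cap W)$ for every $h$. Since the pair is balanced,
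\[
\varphi(W)\le\varphi(Z)=\dim(Z\cap W)-\delta\dim Z\le0.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:density}
The density $\delta$ of a $j$-local pair satisfies $\delta^{2^j}\ge p^{-k}$.
\end{theorem}

\begin{proof}
We use induction on $j$. If $(X,W)$ is $0$-local then $W$ projects onto every $X_u$, so $\dim X\le p^k\dim W$.

Let $j\ge1$. We first reduce to the balanced case. For any graded subspace $Z\ne X$, the quotient pair $(\bar X,\bar W)=(X/Z,(W+Z)/Z)$ is $j$-local. Indeed, the quotient map sends $W\cap X_A$ into $\bar W\cap\bar X_A$, commutes with $\pi_u$, and sends $X_u$ onto $\bar X_u$. Replace $(X,W)$ by a quotient pair of least density. This does not increase $\delta$, since $Z=0$ is allowed. A quotient of a quotient is a quotient, so now every graded $Z$ satisfies
\[
\dim W-\dim(W\cap Z)\ge\delta\,(\dim X-\dim Z).
\]
This says exactly that the pair is balanced.

By Lemma~\ref{lem:square} there is an $h\in\Gamma$ with $\dim(W\cap T_hW)\le\delta^2\dim X$. Its level sets $H_c=\{u:h\cdot u=c\}$, for $c\in\F_p$, give a decomposition $X=\bigoplus_cX_{H_c}$. The map $T_h$ acts on $X_{H_c}$ as a nonzero scalar, so $W\cap X_{H_c}\subseteq W\cap T_hW$. Consequently
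\[
\sum_c\dim(W\cap X_{H_c})\le\dim(W\cap T_hW)\le\delta^2\sum_c\dim X_{H_c}.
\]
Hence there is a level set $H$ such that $X_H\ne0$ and the pair $(X_H,W\cap X_H)$ has density at most $\delta^2$. Here $X_H$ is graded by $\Gamma$, with zero summands outside $H$.

This pair is $(j-1)$-local. To see this, let $A$ have codimension at most $j-1$ and let $u\in A$. If $u\notin H$ there is nothing to check. If $u\in H$, then $A\cap H$ is an affine subspace of codimension at most $j$ containing $u$, and so $\pi_u(W\cap X_{A\cap H})=X_u$. The induction hypothesis now gives $(\delta^2)^{2^{j-1}}\ge p^{-k}$.
\end{proof}

\begin{remark*}
Suppose that $X=\F^\Gamma$, that $W$ is spanned by a set $K$ of characters, and that $j\le k$. Then the pair is $j$-local precisely when $K$ contains a translate of every $j$-dimensional subspace. Such Kakeya sets are studied by Kopparty, Lev, Saraf and Sudan~\cite{KLSS}. In this special case the proof above becomes the familiar device of squaring a density by a random shift, used for instance in~\cite{ADMPT}. Lemma~\ref{lem:square} and the passage to quotients make that device available for arbitrary subspaces.
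\end{remark*}

\section{Separation between $\beta$ and $\lambda$ for hypergraphs}\label{sec:index}

To prove Theorem~\ref{thm:index} we construct, for each prime $p$, an instance that is easy in characteristic $p$ and hard in all others. We then take the union of the instances for $p=2$ and $p=3$.

\begin{definition}
The instance $G_{p,k,j}$ has message set $\F_p^k$. It has a receiver $(u,A\setminus\{u\})$ for every affine subspace $A$ of codimension at most $j$ and every $u\in A$.
\end{definition}

\begin{proposition}\label{prop:affine}
Let $N=p^k$. Then $\lambda^{\F_p}(G_{p,k,j})\le(k+1)^{(p-1)j}$, whereas
\[
\lambda^\F(G_{p,k,j})\ge N^{1-2^{-j}}\qquad\text{whenever }\chr\F\ne p .
\]
\end{proposition}

\begin{proof}
Over $\F_p$, take $t=1$ and broadcast $\sum_uf(u)x_u$ for every monomial $f$ in $k$ variables of degree at most $(p-1)j$. There are at most $(k+1)^{(p-1)j}$ such monomials. An affine subspace $A$ of codimension at most $j$ is defined by $j$ equations $h_a\cdot u=c_a$. Its indicator function is $\prod_{a=1}^j\big(1-(h_a\cdot u-c_a)^{p-1}\big)$, which has degree at most $(p-1)j$. So the broadcast determines $\sum_{u\in A}x_u$, and each receiver subtracts the messages that it knows.

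Now take a valid linear encoding $(\F^t)^N\to\F^\ell$ with $\chr\F\ne p$. Some finite extension of $\F$ contains an element of order $p$. The containments in Lemma~\ref{lem:decode} are preserved by extending scalars, so we may assume that $\F$ itself contains one. Let $W$ be the span of the broadcast forms. By~\eqref{eq:decode} the pair $(X,W)$ is $j$-local, and its density is at most $\ell/(Nt)$. Theorem~\ref{thm:density} gives $\ell/(Nt)\ge N^{-2^{-j}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
For~(i), let $j=\lceil2\log_2\ln(3n)\rceil$. For $p\in\{2,3\}$ let $k_p=\lceil\log_pn\rceil$ and $N_p=p^{k_p}$, so that $n\le N_p<3n$. Let $G_p$ be the restriction of $G_{p,k_p,j}$ to any $n$ of its messages, relabeled $1,\dots,n$. Suppose that $\chr\F\ne p$. Then Proposition~\ref{prop:affine}, Lemma~\ref{lem:operations}(i) and the inequality $1-e^{-z}\le z$ give
\[
\lambda^\F(G_p)\ge n-N_p\big(1-N_p^{-2^{-j}}\big)\ge n-2^{-j}N_p\ln N_p\ge n-\frac{3n}{\ln(3n)} .
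\]
By Lemma~\ref{lem:operations}(ii), the same lower bound holds for $\lambda(G_2\cup G_3)$, while
\[
\beta(G_2\cup G_3)\le2(\log_2n+2)^{2j}=\exp\big(O((\log\log n)^2)\big).
\]

For~(ii), let $j=\lceil\log_2(1/\eps)\rceil$ and $k_p=\lfloor\log_pn\rfloor$, so that $2^{k_2}=n$ and $n/3<3^{k_3}\le n$. Identify the messages of $G_{3,k_3,j}$ with a subset of those of $G_{2,k_2,j}$, and let $G$ be the union of the two instances. Then $\lambda(G)\ge(n/3)^{1-\eps}\ge\frac13n^{1-\eps}$ and $\beta(G)\le2(\log_2n+1)^{2j}$. A receiver is specified by a prime, a point and $j$ affine equations, so there are at most $2n(3n)^j$ receivers.
\end{proof}

\section{Separation between $\beta$ and $\lambda$ for graphs}\label{sec:graph}

For a prime $p$, the \emph{Frankl--Wilson graph} $J_p$ has as its vertices the subsets of $\{1,\dots,p^3\}$ of size $p^2-1$. Two distinct sets $A,B$ are adjacent when $p$ divides $|A\setminus B|$, that is, when
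\[
|A\setminus B|\in\{p,2p,\dots,(p-1)p\}.
\]
The number of vertices is $\binom{p^3}{p^2-1}\ge p^{p^2-1}$. We begin with the usual rank bound for this graph~\cite{FW}, stated for integer-valued polynomials.

\begin{lemma}\label{lem:rank}
Let $f\in\mathbb Q[z]$ have degree less than $p$ and take integer values at integers. Then the matrix $\big(f(|A\setminus B|)\big)_{A,B}$, indexed by the vertices of $J_p$, has rank at most $p^{3p}$ over every field.
\end{lemma}

\begin{proof}
By Newton's interpolation formula, $f(p^2-1-y)=\sum_{r<p}c_r\binom yr$ with integer coefficients $c_r$. So the matrix is an integer combination of the matrices with entries $\binom{|A\cap B|}r$, for $0\le r<p$. This entry counts the $r$-sets contained in both $A$ and $B$. Hence the $r$-th matrix is a sum of $\binom{p^3}r$ zero-one matrices of rank at most one. Finally, $\sum_{r<p}\binom{p^3}r\le p^{3p}$.
\end{proof}

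In~\cite{BC} the polynomial $\prod_{r=1}^{p-1}(z-rp)$ is used, up to a change of variable, in characteristics greater than $p$. It fails in smaller characteristics because its value at $0$ is divisible by $(p-1)!$. This factor can be divided out.

\begin{lemma}\label{lem:integral}
The polynomial $g(z)=\frac1{(p-1)!}\prod_{r=1}^{p-1}(z-rp)$ takes integer values at integers, and $g(0)=(-p)^{p-1}$.
\end{lemma}

\begin{proof}
Choose an integer $b$ with $bp\equiv1\pmod{(p-1)!}$. For every integer $z$,
\[
\prod_{r=1}^{p-1}(z-rp)\equiv p^{p-1}\prod_{r=1}^{p-1}(bz-r)\equiv0\pmod{(p-1)!},
\]
since the second product consists of $p-1$ consecutive integers. The value at $0$ is immediate.
\end{proof}

\begin{proposition}\label{prop:fw}
Let $G$ be an induced subgraph of $J_p$ on $N$ vertices. Then $\lambda^{\F_p}(G)\le p^{3p}$, whereas $\lambda^\F(G)\ge N/p^{3p}$ whenever $\chr\F\ne p$.
\end{proposition}

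\begin{proof}
Over $\F_p$, the matrix with entries $1-|A\setminus B|^{p-1}$ has ones on the diagonal and zeros at distinct non-adjacent pairs. The sender broadcasts the inner products of the message vector with a basis of its row space. Vertex $A$ can then evaluate row $A$ and subtract the terms of its neighbors. By Lemma~\ref{lem:rank} the rate is at most $p^{3p}$.

Now take a valid linear encoding $(\F^t)^N\to\F^\ell$ with $\chr\F\ne p$, and let $W$ be the span of the broadcast forms. By~\eqref{eq:decode}, for each vertex $A$ and each $s\le t$, the space $W$ contains the $s$-th coordinate of $x_A$ plus some form in the messages of the neighbors of $A$. These forms are the rows of an $Nt\times Nt$ matrix $M$ of rank at most $\ell$. Its $t\times t$ blocks satisfy $M_{AA}=I$, and $M_{AB}=0$ for distinct non-adjacent $A,B$.

Let $Q$ be the $N\times N$ matrix over $\F$ with entries $Q_{AB}=g(|A\setminus B|)$. By Lemmas~\ref{lem:rank} and~\ref{lem:integral}, it is well defined, has rank at most $p^{3p}$, and has nonzero diagonal. It vanishes at adjacent pairs. So the block matrix $(Q_{AB}M_{AB})_{A,B}$ is a nonzero multiple of the identity. It is also a submatrix of $Q\otimes M$, and therefore
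\[
Nt\le\rank Q\cdot\rank M\le p^{3p}\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Let $P\ge2$ be the least integer with $P^{P^2-1}\ge n$, so that $P=O(\sqrt{\log n/\log\log n}\,)$. By Bertrand's postulate there are primes $P<p_1<p_2<4P$. Each $J_{p_a}$ has at least $n$ vertices. Let $G$ be the disjoint union of an induced subgraph of $J_{p_1}$ on $\lfloor n/2\rfloor$ vertices and one of $J_{p_2}$ on $\lceil n/2\rceil$ vertices. Proposition~\ref{prop:fw} and Lemma~\ref{lem:operations}(ii) give
\[
\beta(G)\le2(4P)^{12P}\quad\text{and}\quad\lambda(G)\ge\lfloor n/2\rfloor\big/(4P)^{12P}.
\]
The theorem follows with $R=3(4P)^{12P}$.
\end{proof}

\section{Separation between linear and non-linear capacities}\label{sec:network}

We now prove Theorem~\ref{thm:network}. Let $n\ge4$, write $[n]=\{1,\dots,n\}$, and put $m=\lfloor(n-1)/3\rfloor$. Then $m\ge1$, $3m+1\le n$ and $m+1\ge n/3$.

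A \emph{frame} is a tuple $(i,A_1,A_2,A_3)$, where $i\in[n]$ and $A_1,A_2,A_3$ are disjoint $m$-element subsets of $[n]\setminus\{i\}$. A frame determines seven sets, all containing $i$:
\[
B_a=A_a\cup\{i\},\qquad D=B_1\cup B_2\cup B_3,\qquad C_a=D\setminus A_a\qquad(a=1,2,3).
\]
If we record which of the blocks $A_1,A_2,A_3$ each set contains, we obtain the seven nonzero vectors of $\{0,1\}^3$. These vectors represent the Fano matroid in characteristic two and the non-Fano matroid otherwise. Note that the sizes $|B_a|=m+1$, $|C_a|=2m+1$ and $|D|=3m+1$ are distinct.

\begin{definition}
The network $\net_n$ has one source for each message $x_1,\dots,x_n$. For each $S\subseteq[n]$ of size $m+1$, $2m+1$ or $3m+1$ it has an edge between two new nodes, called the \emph{relay} $S$. The tail of this relay has one incoming edge from the source of each $x_v$ with $v\in S$. A receiver \emph{hears} a relay if it has an incoming edge from the head of that relay. Every frame contributes two receivers, both demanding $x_i$:
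\begin{enumerate}[(i)]
\item a \emph{Fano receiver}, which hears $C_1$, $C_2$ and $C_3$;
\item a \emph{non-Fano receiver}, which hears $B_1$, $B_2$, $B_3$ and $D$.
\end{enumerate}
There are no other edges.
\end{definition}

\begin{remark*}
Edges that carry sums over prescribed sets of sources also appear in the sum-networks of Tripathy and Ramamoorthy~\cite{TR}, whose capacity depends strongly on the characteristic. There the receivers demand the sum of all the messages, so the task itself changes with the field.
\end{remark*}

\begin{theorem}[Separation Theorem]\label{thm:separation}
The network $\net_n$ satisfies $\capa(\net_n)\ge1$ and $\lin(\net_n)\le6/(m+1)$.
\end{theorem}

The bound on the capacity comes from a code in which every relay adds up its messages. For the bound on the linear capacity, we use the non-Fano receivers in characteristic two and the Fano receivers in odd characteristic. Both cases rest on one averaging lemma.

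Fix a linear $(t,\ell)$ code for $\net_n$ over a field $\F$. Let $Y_S$ be the span of the forms carried by the relay $S$, so that
\[
Y_S\subseteq X_S\quad\text{and}\quad\dim Y_S\le\ell .
\]
For two relays $P,Q$ and an element $v\in P\cap Q$, define
\[
L_v(P,Q)=X_v\cap\pi_{P\cap Q}(Y_P+Y_Q).
\]
This is the part of $x_v$ that the two relays reveal to someone who knows all the messages outside $P\cap Q$. In what follows, $a,b,c$ always denote $1,2,3$ in some order. In every frame we have
\begin{equation}\label{eq:meet}
B_a\cap D=C_b\cap C_c=B_a .
\end{equation}

\begin{lemma}[Hidden Demand]\label{lem:hidden}
For a uniformly random frame and each $a\in\{1,2,3\}$,
\[
\E\dim L_i(B_a,D)\le\frac{2\ell}{m+1}\quad\text{and}\quad\E\dim L_i(C_b,C_c)\le\frac{2\ell}{m+1}.
\]
\end{lemma}

\begin{proof}
Let $(P,Q)$ be either $(B_a,D)$ or $(C_b,C_c)$. Condition on the three sets $B_a$, $A_b$ and $A_c$. They determine $P$ and $Q$, since
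\[
C_b=B_a\cup A_c,\qquad C_c=B_a\cup A_b,\qquad D=B_a\cup A_b\cup A_c .
\]
Each choice of $i\in B_a$ completes them to exactly one frame. So $i$ is conditionally uniform on the $m+1$ elements of $B_a=P\cap Q$.

The spaces $L_v(P,Q)$, for $v\in B_a$, lie in distinct summands $X_v$, so their sum is direct. They also all lie in $\pi_{B_a}(Y_P+Y_Q)$, which has dimension at most $2\ell$. Hence $\sum_{v\in B_a}\dim L_v(P,Q)\le2\ell$, and the conditional expectation is at most $2\ell/(m+1)$.
\end{proof}

\subsection{Linear codes in characteristic two}

In characteristic two, a non-Fano receiver can decode only if three pairs of its relays together reveal all of its demand.

\begin{lemma}[Even Characteristic Containment]\label{lem:even}
If $\chr\F=2$, then every frame satisfies
\[
X_i\subseteq L_i(B_1,D)+L_i(B_2,D)+L_i(B_3,D).
\]
\end{lemma}

\begin{proof}
Let $f\in X_i$. Applying Lemma~\ref{lem:decode} to the non-Fano receiver of the frame, we can write
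\[
f=w_0+w_1+w_2+w_3\qquad\text{with }w_0\in Y_D\text{ and }w_a\in Y_{B_a}.
\]
The projection $\pi_{A_a}$ annihilates $f$, $w_b$ and $w_c$, so it annihilates $w_0+w_a$. Thus the form $f_a=\pi_i(w_0+w_a)$ equals $\pi_{B_a}(w_0+w_a)$. By~\eqref{eq:meet} it belongs to $L_i(B_a,D)$. Summing over $a$, we find
\[
f_1+f_2+f_3=\pi_i(3w_0+w_1+w_2+w_3)=f+2\pi_i(w_0)=f.\qedhere
\]
\end{proof}

\subsection{Linear codes in odd characteristic}

In odd characteristic the Fano receivers play the same role.

\begin{lemma}[Odd Characteristic Containment]\label{lem:odd}
If $\chr\F\ne2$, then every frame satisfies
\[
X_i\subseteq L_i(C_2,C_3)+L_i(C_1,C_3)+L_i(C_1,C_2).
\]
\end{lemma}

\begin{proof}
Let $f\in X_i$. Applying Lemma~\ref{lem:decode} to the Fano receiver of the frame, we can write
\[
f=w_1+w_2+w_3\qquad\text{with }w_a\in Y_{C_a}.
\]
The projection $\pi_{A_a}$ annihilates $f$ and $w_a$, so it annihilates $w_b+w_c$. Thus the form $f_a=\pi_i(w_b+w_c)$ equals $\pi_{B_a}(w_b+w_c)$. By~\eqref{eq:meet} it belongs to $L_i(C_b,C_c)$. Now
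\[
f_1+f_2+f_3=2\pi_i(w_1+w_2+w_3)=2f,
\]
and $2$ is invertible in $\F$.
\end{proof}

\subsection{Tight separation between the linear and non-linear capacities}

It remains to combine the lemmas and to describe the non-linear code. As in~\cite{DFZ}, that code uses a different arithmetic for each kind of receiver.

\begin{proof}[Proof of Theorem~\ref{thm:separation} (Separation Theorem)]
Consider any linear $(t,\ell)$ code. Apply Lemma~\ref{lem:even} or Lemma~\ref{lem:odd}, according to the characteristic. For every frame, it bounds $t=\dim X_i$ by a sum of three dimensions. By Lemma~\ref{lem:hidden}, each of the three has average at most $2\ell/(m+1)$ over all frames. Hence $t\le6\ell/(m+1)$.

Next we give a binary $(t,t+1)$ code for every $t\ge1$. Each source sends its $t$-bit message on all of its edges, and the head of each relay forwards what it receives. The value $y_S$ carried by the relay $S$ depends on the size of $S$.
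\begin{itemize}
\item If $|S|=2m+1$, then $y_S$ is the bitwise \textsc{xor} of the messages $x_v$ with $v\in S$.
\item Otherwise $y_S=\sum_{v\in S}x_v\bmod2^{t+1}$, where each message is read as an integer in $\{0,\dots,2^t-1\}$.
\end{itemize}
Fix a frame. Each block $A_a$ lies in exactly two of the sets $C_1,C_2,C_3$, and $i$ lies in all three. So the Fano receiver computes
\[
y_{C_1}\oplus y_{C_2}\oplus y_{C_3}=x_i .
\]
The non-Fano receiver computes
\[
y_{B_1}+y_{B_2}+y_{B_3}-y_D\equiv2x_i\pmod{2^{t+1}},
\]
which determines $x_i$ because $0\le2x_i<2^{t+1}$. Letting $t\to\infty$ gives $\capa(\net_n)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
The first assertion follows from Theorem~\ref{thm:separation}, since $m+1\ge n/3$.

The second is the standard time-sharing bound. Let $\net$ be any network with $n$ messages. Let $\mu$ be the smallest size of a set of edges separating some receiver from the source of its demand. Once all the other messages are fixed, the symbols on these edges must determine the demanded message. So every $(t,\ell)$ code has $t\le\mu\ell$, and $\capa(\net)\le\mu$. We may assume that $\mu\ge1$.

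The multicast theorem~\cite{LYC} states that if there is a single message, and every cut between its source and any of its receivers has at least $\mu$ edges, then there is a linear $(\mu,1)$ code over every sufficiently large finite field. Apply this to each of the $n$ messages separately, over a common field, and run the resulting codes side by side. This gives a linear $(\mu,n)$ code for $\net$. Hence $\lin(\net)\ge\mu/n\ge\capa(\net)/n$.
\end{proof}

\end{document}
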